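\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\pl}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{main}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}

\begin{document}

\title[Hard spheres with thermal walls]{The Boltzmann-Grad limit\\ for hard spheres\\ in a vessel with thermal walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Boltzmann equation, Hard spheres, Diffuse reflection, Velocity averaging, Renewal equation}

\subjclass[2020]{82C40, 35Q20 (82C22, 60K05)}

\begin{abstract}
Consider a gas of hard spheres in a bounded $C^2$ domain of $\R^3$, whose wall re-emits each incident sphere with a random velocity, distributed for instance under the Maxwellian at the local wall temperature. This temperature need be neither continuous nor nearly constant. We prove Lanford's theorem for this system: on a time interval independent of the diameter $\e$ of the spheres, the dynamics is well defined outside an event of probability at most $e^{-c/\e}$, and the empirical measure converges in the Boltzmann-Grad limit to the solution of the Boltzmann equation with diffuse reflection. The time interval is arbitrarily long if the gas is sufficiently rarefied. Earlier derivations in domains with boundary concern walls that conserve energy. The proof does not use the BBGKY hierarchy. It treats the gas as a system of absorbing holes, and adapts the method of [Bernard, E., Caglioti, E., Golse, F., SIAM J. Math. Anal. \textbf{42} (2010), 2082--2113].
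\end{abstract}

\maketitle

\section{Introduction}

Much is known about the derivation of the Boltzmann equation from mechanics when the gas is isolated, and very little when it exchanges energy with its container. We begin with the first situation.

Take $N$ hard spheres of diameter $\e$, initially almost independent, and let $\e\to0$ with $N\e^2$ of order one. Lanford \cite{Lanford} proved that their distribution in phase space converges to a solution of the Boltzmann equation during a fraction of the mean free time; see also \cite{CIP,GST}. Illner and Pulvirenti \cite{IP} removed the restriction on time for a rare cloud in the vacuum. Deng, Hani and Ma \cite{DHM1,DHM2} have reached the whole lifespan of a regular solution. Their theorem has been extended to short range potentials \cite{DJW,OAI}, and Lanford's theorem to singular initial data \cite{Qi}. These recent works are set in the Euclidean space or in a torus.

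In applications, on the other hand, the Boltzmann equation is usually posed in a vessel whose wall has a prescribed temperature $\Theta(y)$ at each point $y$. The standard description of such a wall is Maxwell's diffuse reflection condition
$$
f(t,y,v)=\frac{e^{-|v|^2/2\Theta(y)}}{2\pi\Theta(y)^2}\int_{u\cdot n<0}f(t,y,u)|u\cdot n|\,du\,,\qquad v\cdot n>0\,,
$$
where $n$ is the inward normal. The kinetic theory of heat conduction is built on this condition: see for instance \cite{CIP,EGKM}. It has an obvious counterpart for particles, in which a sphere reaching the wall leaves it with a new, random velocity. This leads to the following question.

\smallskip
\noindent
\textbf{Problem.} Show that a gas of hard spheres, enclosed by a diffusely reflecting wall with an arbitrary temperature profile, is governed in the Boltzmann-Grad limit by the Boltzmann equation with the boundary condition above.

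\smallskip
The problem is discussed by Le Bihan in the introduction of \cite{LeBihan}. He explains why Lanford's argument seems hard to adapt, and points out that the particle dynamics is not even known to be well defined. To our knowledge the problem has remained open, however short the time interval. We solve it here in space dimension $3$, on the same kind of time interval as in Lanford's theorem.

The method comes from a linear problem, namely the homogenization of a transport equation in a domain with absorbing holes, solved by Bernard, Caglioti and Golse \cite{BCG}. In the present paper the holes are the spheres of the gas themselves.

\section{The model}

Let $\Omega\subset\R^3$ be a bounded open set with $C^2$ boundary, inward unit normal $n$ and surface element $dS$. The centers of the spheres move freely in $\Omega$, at mutual distances at least $\e$. When two spheres with centers $x$, $x+\e\omega$ (where $|\omega|=1$) and velocities $v,v_*$ meet, a \textit{collision} occurs, and the velocities become
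$$
v'=v-((v-v_*)\cdot\omega)\omega\,,\qquad v'_*=v_*+((v-v_*)\cdot\omega)\omega\,.
$$
We set $b:=((v-v_*)\cdot\omega)_+$ and $\la v\ra:=1+|v|$.

When a center reaches a point $y\in\pl\Omega$ with velocity $u$, we speak of a \textit{visit} to the wall. The sphere then receives a new velocity, drawn from the probability $R(y,u,v)\,v\cdot n(y)\,dv$ on $\{v\cdot n(y)>0\}$. The kernel $R$ and the initial density $f^{in}$ are Borel functions, and our only assumption is that, for some $A,\beta>0$,
\begin{equation}\label{Hyp}
0\le R(y,u,v)\le Ae^{-6\beta|v|^2}\,,\qquad 0\le f^{in}(x,v)\le Ae^{-6\beta|v|^2}\,.
\end{equation}
This covers diffuse reflection at any measurable temperature lying between two positive constants, as well as walls sliding tangentially at bounded speed. No reciprocity relation is required.

Fix $\kappa\in(0,1]$ and put
$$
\mu:=\kappa/\e^2\,.
$$
The initial configuration is grand canonical: the probability of finding $N$ spheres at $z_i=(x_i,v_i)$, $1\le i\le N$, is proportional to
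\begin{equation}\label{GC}
\frac{\mu^N}{N!}\prod_{i<j}\ind_{|x_i-x_j|>\e}\prod_if^{in}(z_i)\,dz_i\,.
\end{equation}
Each sphere carries its own sequence of independent uniform random variables, the $k$-th of which serves to draw its velocity at its $k$-th visit. We denote by $\xi$ the initial configuration together with these marks. Thus $\xi$ determines the motion of the gas, and also the motion that any subset of the spheres would have in the absence of the others.

Collisions and visits are called \textit{events}. The dynamics is defined up to the first time $\zeta\le+\infty$ at which events accumulate, two events coincide, or a contact is tangential. For $t<\zeta$, the empirical measure is
$$
\pi^\e_t(h):=\frac1\mu\sum_ih(x_i(t),v_i(t))\,.
$$

The expected limiting problem is
$$
(B)\left\{
\begin{array}{ll}
\pl_tf+v\cdot\nabla_xf=\kappa Q(f,f)\,,&x\in\Omega,\ t>0,
\\[2mm]
f(t,y,v)=\displaystyle\int_{u\cdot n<0}R(y,u,v)f(t,y,u)|u\cdot n|\,du\,,\quad&y\in\pl\Omega,\ v\cdot n>0,
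\\[4mm]
f(0,x,v)=f^{in}(x,v)\,,
\end{array}
\right.
$$
with $Q(f,f)(v)=\iint(f(v')f(v'_*)-f(v)f(v_*))\,b\,d\omega dv_*$.

Two earlier derivations in domains with boundary are closest to ours. Dolmaire \cite{Dolmaire} treats a half-space with specular reflection. Le Bihan \cite{LeBihan} treats a slab whose walls randomize the direction of a sphere and preserve its speed. Both results hold for short times. In both, the energy is conserved and every Gibbs measure is invariant, which is what Lanford's a priori bounds rely on.

With a thermal wall there is no such invariance. Every visit may bring energy in, so that the visits have to be counted. The diameters of all the spheres add up to a length of order $1/\e$. There are therefore enough spheres to form chains across the vessel, and a sphere held against the wall by such a chain could visit it arbitrarily often. For smooth interactions, where this does not occur, the process has been constructed in \cite{GLP}.

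The argument of \cite{BCG} runs as follows. The solution of the transport equation is decomposed according to the \textit{age} of the velocity, that is, the time elapsed since it last jumped. This leads to a renewal equation. Besides, absorption by the holes contributes only a bounded measure to the transport equation, so that velocity averages are strongly compact although the solution oscillates. Here the age variable gives a renewal inequality for the flux at the wall, and a bound of order $\e$ on recollisions, which is just enough to exclude the chains. The compactness argument, applied to the density of spheres that could be added to the gas without touching it, yields Boltzmann's molecular chaos.

Other ingredients are borrowed as well. Clusters of colliding spheres go back to Sinai, and are used to derive the Boltzmann equation in \cite{BGSS}. Integrating over a collision graph one vertex at a time, in a freely chosen order, is a feature of \cite{DHM1}. Rezakhanlou \cite{Reza} obtained molecular chaos from velocity averaging for a system with stochastic collisions. Renewal equations for the wall flux of a collisionless gas appear in \cite{AG}.

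\section{The main results}

Let $U_th(z)$ be the expectation of $h$ at time $t$ for a single sphere starting from $z$ and subject to the wall law. Write $\la f,h\ra=\iint fh\,dxdv$. By a \textit{solution} of $(B)$ on $[0,T]$ we mean a measurable function $f$ such that $0\le f\le Ce^{-c|v|^2}$ for some $C,c>0$, and such that Duhamel's formula
\begin{equation}\label{Mild}
\la f(t),h\ra=\la f^{in},U_th\ra+\kappa\int_0^t\la Q(f,f)(s),U_{t-s}h\ra\,ds
\end{equation}
holds for each $t\in[0,T]$ and each bounded Borel function $h$.

The first result concerns the existence of the dynamics.

\begin{main}\label{T1}
Assume (\ref{Hyp}). There is a constant $C_0$, depending only on $\Omega,A,\beta$, with the following property. If
\begin{equation}\label{Time}
\kappa\,Te^{C_0T}\le1/C_0\,,
\end{equation}
then there is $c>0$ such that $\Pb(\zeta\le T)\le e^{-c/\e}$ for all small enough $\e$.
\end{main}

The second result identifies the limit.

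\begin{main}\label{T2}
Under the assumptions of Theorem \ref{T1},
\begin{enumerate}
\item the problem $(B)$ has a unique solution $f$ on $[0,T]$;
\item for each $t\in[0,T]$, each Borel function $h$ such that $h/(1+|v|^2)$ is bounded, and each $\alpha>0$,
$$
\Pb\big(\zeta>T\hbox{ and }|\pi_t^\e(h)-\la f(t),h\ra|\le\alpha\big)\to1\quad\hbox{ as }\e\to0^+\,.
$$
\end{enumerate}
\end{main}

Statement (2) includes the convergence of the densities of mass, momentum and energy. Condition (\ref{Time}) can be read in two ways. For $\kappa=1$ and data of any size, it holds for $T$ small, as in Lanford's theorem. For any given $T$, it holds for $\kappa$ small; each sphere may then cross the vessel many times. In neither case is the gas assumed to be near an equilibrium.

Theorem \ref{T1} is proved in section 4, and Theorem \ref{T2} in section 5. In section 4, the constants $C,c>0$ depend only on $\Omega,A,\beta$. In section 5 they may also depend on $\kappa$, $T$ and the test functions.

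\section{The particle system up to time $T$}

We shall split the gas into a part without recollisions, whose distribution is explicit, and a remainder, which we show to be too small to form a chain across the vessel.

\subsection{Systems of few spheres}

We first dispose of the usual pathologies.

\begin{Lemma}\label{L1}
Almost surely, either $\zeta=+\infty$, or there are infinitely many visits before time $\zeta$.
\end{Lemma}

\begin{proof}
Fix $N$. Between two events the system follows a free trajectory in $\R^{3N}$. The set of such trajectories has dimension $6N$ and carries the Liouville measure, which coincides with the flux measure through any hypersurface.

Each type of contact defines a $C^2$ hypersurface of $\R^{3N}$, and any two of these are transverse. The trajectories tangent to one of them, or meeting the intersection of two of them, form $C^1$ images of manifolds of dimension $6N-1$, hence a null set. A collision preserves the flux measure, and a visit transforms an absolutely continuous law into another one. By induction, the trajectory following the $k$-th event has an absolutely continuous law, and the next event is a.s. a single, non tangential contact.

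Finally, collisions cannot accumulate after the last visit, since the number of binary collisions of $N$ equal hard spheres in $\R^3$ is bounded by a function of $N$ \cite{BFK}.
\end{proof}

The next lemma combines two classical multipliers: an extension of the normal field, as in trace estimates for the Boltzmann equation \cite{AM}, and the sum of the mutual distances, as in virial estimates for hard spheres \cite{Denlinger}.

\begin{Lemma}\label{L2}
There are $\delta,\theta_0>0$, depending only on $\Omega,A,\beta$, and a function $L$ of configurations of $k$ spheres, equal to $k$ if $k>\delta/\e$, with the following properties when $k\le\delta/\e$:

\noindent
a) $\sum_i(1+\frac12|v_i|^2)\le L\le C\sum_i(1+|v_i|^2)$;

\noindent
b) $L$ does not increase at collisions, and $\dot L\le CL$ between events;

\noindent
c) given the state before a visit, the jump $\Delta L$ at that visit satisfies $\E\Delta L\le-1$ and $\E e^{\theta\Delta L}\le1$ for $0\le\theta\le\theta_0$;

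\noindent
d) if $L\le\delta/\e$, adding any number of spheres with velocities $w_j$ increases $L$ by at most $C\sum_j(1+|w_j|^2)$.

In particular, an isolated system of at most $\delta/\e$ spheres a.s. makes finitely many visits in any bounded time interval.
\end{Lemma}

\begin{proof}
Extend $n$ to a bounded $C^1$ field on $\R^3$ with Lipschitz constant $\Lambda$, and set
$$
B_i:=\e\sum_{j\ne i}\frac{x_i-x_j}{|x_i-x_j|}\,,\qquad V:=\sum_i(n(x_i)+\Lambda B_i)\cdot v_i\,.
$$
For $k\le\delta/\e$ we define
$$
L:=\sum_i(a_1+|v_i|^2)-a_2V\,,\qquad\hbox{with }\delta:=\frac1{a_2\Lambda}\,.
$$
Then $a_2\Lambda|B_i|\le1$. Once $a_2$ is chosen, a) holds for $a_1$ large enough.

Between events, $\sum_iB_i\cdot v_i$ is the derivative of $\e\sum_{i<j}|x_i-x_j|$, a convex function of time. Hence $\dot V\ge-\Lambda\sum_i|v_i|^2$. At a collision with $x_j=x_i+\e\omega$, the velocities $v_j$ and $v_i$ jump by $b\omega$ and $-b\omega$. The gradient of $|x|$ being monotone, $(B_j-B_i)\cdot\omega\ge2\e$. Thus $V$ jumps by at least $b(2\Lambda\e-\Lambda\e)\ge0$, which proves b).

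At a visit with incoming velocity $u$ and outgoing velocity $v$, since $u\cdot n<0$,
$$
\Delta L\le|v|^2-|u|^2-a_2v\cdot n+|v|+|u|\le Y:=|v|^2+|v|+1-a_2v\cdot n\,.
$$
By (\ref{Hyp}), $\Pb(v\cdot n\le r)\le Cr^2$, so that $\E(v\cdot n)\ge c$. We choose $a_2$ so that $\E Y\le-1$. Using (\ref{Hyp}) again, $\E e^{\theta Y}\le1-\theta+C\theta^2$ for small $\theta$, which gives c).

Suppose that $k'$ spheres are added. If $k+k'>\delta/\e$, statement d) follows from $L\ge k$. Otherwise the new pairs change $\sum_iB_i\cdot v_i$ by at most
$$
\e k'\sum_i|v_i|+\e(k+k')\sum_j|w_j|\le\delta\sum_j(1+|w_j|)\,,
$$
and d) follows as well.

By b) and c), the process $e^{-Ct}L_t+\sum_{s\le t}e^{-Cs}$, where $s$ runs through the times of visits, is a nonnegative supermartingale when stopped at any given visit. Hence the expected number of visits before time $t$ is at most $e^{Ct}L_0$.
\end{proof}

From now on $\e<\delta$. For $t<\zeta$, join two spheres by one edge for each of their collisions in $[0,t]$. The connected components of this multigraph are the \textit{clusters} at time $t$. A cluster is \textit{regular} if it contains no cycle, and \textit{irregular} otherwise; the same words apply to its spheres. An irregular sphere remains irregular. A regular cluster becomes irregular either by colliding with an irregular sphere, or through a collision between two of its own spheres.

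Let $L_t$ be the value of $L$ on the set of all irregular spheres at time $t$, so that $L_0=0$, and let
$$
\sigma:=\inf\{t<\zeta\,|\,L_t\ge\delta/\e\}\,,\qquad\inf\emptyset=+\infty\,.
$$
Then, almost surely,
\begin{equation}\label{SigmaZeta}
\sigma<\zeta\quad\hbox{ or }\quad\sigma=\zeta=+\infty\,.
\end{equation}
Indeed, suppose that $\sigma=+\infty$ and $\zeta<+\infty$. The spheres that become irregular before $\zeta$ form an isolated system of at most $\delta/\e$ spheres. Each of the other spheres has finitely many collisions, after which it moves alone. Apply Lemma \ref{L2} to each subset of $\xi$ with at most $\delta/\e$ elements, and to each single sphere after each event. We find that the number of visits is a.s. finite, contrary to Lemma \ref{L1}.

\subsection{A formulation in terms of trees}

A \textit{chord} is a maximal piece of a free trajectory $s\mapsto(x+sv,v)$ lying in $\Omega$. The set of chords carries the Liouville measure $d\ell$. It equals $dxdv$ on the chords present at a given time, and $|v\cdot n|\,dsdSdv$ in terms of either endpoint. On the chords that come into contact with a given moving sphere, counted with multiplicity,
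\begin{equation}\label{Cyl}
d\ell=\e^2b\,dsd\omega dv\,,
\end{equation}
where $s$ is the time of contact and $x+\e\omega$, $v_*$ are the center and velocity of that sphere.

An \textit{arc} is the restriction of a chord to a time interval. A \textit{tree with horizon $t$} is a finite family of arcs in the time interval $[0,t]$, which are the edges of a connected graph without cycles. Its vertices are of four kinds, each endowed with a measure:
\begin{itemize}
\item \textit{initial vertices}, where one arc starts at time $0$, with measure $f^{in}dxdv$;
\item \textit{final vertices}, where one arc ends at time $t$, with measure $dxdv$;
\item \textit{wall vertices}, where an arc with velocity $u$ ends at $y\in\pl\Omega$ and an arc with velocity $v$ starts, with measure $R(y,u,v)|u\cdot n||v\cdot n|\,dsdS(y)dudv$;
\item \textit{collision vertices}, where two arcs end at $(x,v)$, $(x+\e\omega,v_*)$ and two arcs start at $(x,v')$, $(x+\e\omega,v'_*)$, with measure $\kappa b\,dsdxdvdv_*d\omega$.
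\end{itemize}
A tree describes the motion of a set of spheres which ignore each other away from the collision vertices. It is \textit{proper} if these spheres are otherwise at distances greater than $\e$. It \textit{avoids} $\xi$ if, up to the horizon, they stay at distance greater than $\e$ from the spheres of the gas started from $\xi$. The history of a regular cluster $\mathcal C$ is a proper tree $\T_{\mathcal C}$.

The \textit{size} $|\T|$ of a tree is the sum of $1+|v|^2$ over the arcs starting at its initial and wall vertices. A tree has at most $3|\T|$ arcs, and $\sum_i(1+|v_i|^2)\le|\T|$ at all times.

Each vertex measure can be written as $d\ell$ times a kernel, $\ell$ being any one of the chords at that vertex. For a collision vertex, this is because $dsdxdv=dsd\ell$, and because the collision law preserves $dvdv_*$ and $|(v-v_*)\cdot\omega|$. Given a graph with $k$ numbered spheres, choose one arc as the root. Integrate its chord against $d\ell$, and then each vertex against its kernel, moving away from the root and requiring each arc to start before it ends. Moving the root across a vertex does not change the resulting measure, which is thus independent of the root. Dividing by $k!$ and summing over all numbered graphs defines a measure $\m_t$ on trees with horizon $t$. A tree with a marked arc has no symmetry. Hence the $\m_t$-integral of a sum over arcs is a sum over unnumbered rooted graphs, with no combinatorial factor.

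The following identity is a dynamical form of the Georgii-Nguyen-Zessin formula \cite{NZ}.

\begin{Prop}\label{P1}
For each measurable $H\ge0$,
$$
\E\Big[\ind_{t<\sigma}\sum_{\mathcal C}H(\T_{\mathcal C},\xi\setminus\mathcal C)\Big]
=\mu\,\E\Big[\ind_{t<\sigma}\int H(\T,\xi)\ind_{\T\ \mathrm{proper}}\ind_{\T\ \mathrm{avoids}\ \xi}\,\m_t(d\T)\Big],
$$
where the sum bears on the regular clusters at time $t$. The horizon may be replaced with a measurable function of the arguments of $H$, such as the instant just before or just after a prescribed contact.
\end{Prop}

\begin{proof}
Give $k$ numbered spheres the measure $\mu^{k-1}\prod_if^{in}(z_i)dz_i$ and independent marks. Restrict to the data whose isolated motion begins with the events of a given tree graph. We claim that the image of this measure is the measure constructed above for that graph, restricted by the absence of any other contact up to the last event.

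This is clear if there is no event. Otherwise remove the last event and argue by induction. If it is a visit, take the incoming arc as the root: the law of the new velocity is the kernel of a wall vertex. If it is a collision, the graph splits into two trees, which we root at the two incoming arcs. By (\ref{Cyl}), the measure $\mu\,d\ell d\ell_*$ on pairs of chords coming into contact is that of a collision vertex. The claim follows. The horizon plays no role in it, and only restricts the domain of integration afterwards. It may therefore depend on the variables.

Next, (\ref{GC}) shows that the expectation of a sum over the subsets $\mathcal C\subset\xi$ with $k$ elements of a function of $(\mathcal C,\xi\setminus\mathcal C)$ is obtained as follows. One integrates the same function of $(\mathcal C,\xi)$ against $\frac{\mu^k}{k!}\prod_if^{in}(z_i)dz_i$, the law of the marks of $\mathcal C$ and the law of $\xi$, excluding initial overlaps.

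Finally, $\mathcal C$ is a regular cluster of $\xi\cup\mathcal C$ at time $t$ if and only if its isolated motion is a proper tree avoiding $\xi$. In that case the spheres of $\xi$ move up to time $t$ as if $\mathcal C$ were absent. In particular $(L_s)_{s\le t}$ and the condition $t<\sigma$ are the same for $\xi$ and for $\xi\cup\mathcal C$.
\end{proof}

A tree can be \textit{prolonged} from $t$ to $t'>t$ by letting its spheres move independently under the wall law. The wall kernel being a probability, this maps $\m_t$ onto the restriction of $\m_{t'}$ to the trees with no collision vertex in $(t,t']$.

\subsection{The age variable and a renewal inequality}

Fix a horizon $t\le T$, and cut a tree at a point $(s,x,v)$ of one of its arcs. This leaves a \textit{past branch}, attached to the beginning of the arc, and a \textit{future branch}, attached to its end. Each is distributed under the product of its kernels, and has a size defined as above. Let $\psi(s,x,v)$ and $\eta(s,x,v)$ be the integrals of $\exp(\beta\times\hbox{size})$ over past and future branches respectively. They are set equal to $0$ for $x\notin\overline\Omega$.

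\begin{Lemma}\label{L3}
If (\ref{Time}) holds with $C_0$ large enough, then
$$
\psi\le Ke^{-4\beta|v|^2}\,,\qquad\eta\le Ke^{\beta|v|^2}\,,\qquad\hbox{with }K:=Ce^{CT}\,.
$$
\end{Lemma}

\begin{proof}
Let $\tau_\pm(x,v)$ be the first time $\tau>0$ such that $x\pm\tau v\in\pl\Omega$. Put $M(v):=Ae^\beta e^{-5\beta|v|^2}$, and introduce the wall fluxes
$$
J(s,y):=\int_{v\cdot n<0}\psi(s,y,v)|v\cdot n|\,dv\,,\qquad J^*(s,y):=\int_{v\cdot n>0}M(v)\eta(s,y,v)\,v\cdot n\,dv\,.
$$
Decompose the past branch according to the age $\tau$ of the velocity $v$, and the future branch according to the time left before its next jump. This gives
\begin{equation}\label{Age}
\begin{aligned}
\psi(s,x,v)&\le M(v)\big(1+\ind_{\tau_-\le s}J(s-\tau_-,x-\tau_-v)\big)+\int_0^sq(s-\tau,x-\tau v,v)\,d\tau\,,
\\
\eta(s,x,v)&\le1+\ind_{\tau_+\le t-s}J^*(s+\tau_+,x+\tau_+v)+\int_0^{t-s}q^*(s+\tau,x+\tau v,v)\,d\tau\,,
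\end{aligned}
\end{equation}
where
$$
\begin{aligned}
q(s,x,v)&:=\kappa\iint\psi(s,x,v')\psi(s,x-\e\omega,v'_*)\eta(s,x-\e\omega,v_*)\,b\,d\omega dv_*\,,
\\
q^*(s,x,v)&:=\kappa\iint\eta(s,x,v')\eta(s,x+\e\omega,v'_*)\psi(s,x+\e\omega,v_*)\,b\,d\omega dv_*\,.
\end{aligned}
$$
Integrating (\ref{Age}) in $v$ at the wall yields renewal inequalities for $J$ and $J^*$. Let us bound the Laplace transform of their kernels. As $\pl\Omega$ is $C^2$, one has $|(y-y')\cdot n(y)|\le C|y-y'|^2$ for $y,y'\in\pl\Omega$. A chord of duration $\tau$ therefore satisfies
\begin{equation}\label{Short}
|v\cdot n|\le C\tau|v|^2\quad\hbox{ at both endpoints.}
\end{equation}
Hence we can fix $\lambda$ such that, at every point of the wall,
\begin{equation}\label{Laplace}
\int_{\pm v\cdot n>0}M(v)e^{-\lambda\tau_\pm}|v\cdot n|\,dv\le\frac C\lambda\le\frac12\,.
\end{equation}

The inequalities (\ref{Age}) remain true if branches are limited to $j+1$ vertices on the left and to $j$ vertices on the right. We prove by induction on $j$ that
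$$
\psi\le Ke^{-\beta(5-s/T)|v|^2},\quad\eta\le Ke^{\beta(1-s/T)|v|^2},\quad J\le K_0e^{\lambda s},\quad J^*\le K_0e^{\lambda(T-s)}.
$$
All four functions vanish for $j=0$. If the bounds hold at rank $j$, conservation of energy gives
$$
q\le C\kappa K^3\la v\ra e^{-\beta(5-s/T)|v|^2}\,,\qquad q^*\le C\kappa K^3\la v\ra e^{\beta(1-s/T)|v|^2}\,.
$$
Now $\int_0^T\la v\ra e^{-\beta\tau|v|^2/T}d\tau\le CT$. Provided that $C\kappa TK^3\le1$, the two integrals in (\ref{Age}) are thus at most $e^{-\beta(5-s/T)|v|^2}$ and $e^{\beta(1-s/T)|v|^2}$. By (\ref{Laplace}), at rank $j+1$,
$$
J\le C_1+\tfrac12K_0e^{\lambda s}\,,\qquad J^*\le C_1+\tfrac12K_0e^{\lambda(T-s)}\,,
$$
with $C_1$ depending only on $A,\beta$. The induction closes with $K_0=2C_1$ and $K=(1+Ae^\beta)(2+K_0e^{\lambda T})$. The condition $C\kappa TK^3\le1$ follows from (\ref{Time}).
\end{proof}

\subsection{The measure of recollisions}

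We need two elementary facts on the velocities at a collision.

\begin{Lemma}\label{L4}
Let $\gamma>0$. With constants depending only on $\gamma$:

\noindent
a) under the measure $e^{-4\gamma(|v|^2+|v_*|^2)}b\,dvdv_*d\omega$, any two $w,w'$ of the four velocities $v,v_*,v',v'_*$ have a joint density at most
$$
C(1+|w-w'|^{-1})e^{-\gamma(|w|^2+|w'|^2)}\,;
$$

\noindent
b) under the measure $(1+|w-w'|^{-1})e^{-\gamma|w|^2}dw$, a ball of radius $\rho$ has mass at most $C\min(1,\rho^2)$. For each straight line $\Delta$, the set $\{\dist(w,\Delta)\le\rho\la w\ra\}$ has mass at most $C\min(1,\rho^{6/5})$.
\end{Lemma}

\begin{proof}
The square root of the Gaussian weight in a) is at most $e^{-\gamma(|w|^2+|w'|^2)}$. This settles the pairs $(v,v_*)$ and $(v',v'_*)$, since $\int b\,d\omega=\pi|v-v_*|$. For the pair $(v,v')$, write $v_*=v-b\omega+z$ with $z\perp\omega$. Then
$$
b\,dv_*d\omega=b\,dbd\omega dz=|v-v'|^{-1}dv'dz\,,
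$$
and the rest of the Gaussian weight has a bounded integral in $z$. The other pairs follow by symmetry. Indeed, under $b\,d\omega$ the direction of $v'-v'_*$ is uniformly distributed, so that $v'$ and $v'_*$ can be exchanged.

The bound for a ball is immediate. The second set in b) has mass $O(\rho^2)$ under $e^{-\gamma|w|^2}dw$, as one sees by summing over the shells $j\le|w|<j+1$. We conclude by H\"older's inequality with exponents $5/3$ and $5/2$.
\end{proof}

It is essential for Theorem \ref{T1} that there be no logarithmic loss in the next estimate.

\begin{Lemma}\label{L5}
For each $t\le T$,
$$
\int e^{\beta|\T|/2}\ind_{\T\ \mathrm{not\ proper}}\,\m_t(d\T)\le CK^6\,T\e\,.
$$
\end{Lemma}

\begin{proof}
Two arcs sharing a vertex have no contact away from it. A tree that is not proper thus contains two arcs $e,e'$ without a common vertex, which are within distance $\e$ at some time. We bound the indicator by the number of such pairs. Let
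$$
e,\ P,\ e_1,\ P_1,\ e_2
$$
be the first arcs and vertices on the path from $e$ to $e'$ in the graph; possibly $e_2=e'$. Each of $P,P_1$ is a wall or collision vertex. Call $w,v_1,v_2$ the velocities on $e,e_1,e_2$. Call $(s,x)$ the endpoint of $e_1$ at $P$, and $(s_1,x_1)$ the endpoint of $e_2$ at $P_1$. Let $X(\cdot)$ be the free trajectory carrying $e'$, extended to all times, and $W$ its velocity. No order between $s$ and $s_1$ is assumed.

\smallskip
\noindent
\textit{Step 1: the weights.} Root the tree at $P_1$. At most six branches hang from $P$ and $P_1$. By Lemma \ref{L3}, each contributes at most $Ke^{-4\beta|v|^2}$ if its arc enters the vertex, and $Ke^{\beta|v|^2}$ if it leaves it. If $P$ or $P_1$ is a wall vertex, it contributes a factor at most $M(v)$, with $v$ the emitted velocity.

Let $\mathcal E$ be the sum of $|v|^2$ over the entering branches and the emitted velocities. By conservation of energy, $\mathcal E$ bounds the sum of $|v|^2$ over the leaving branches, and also each squared speed at $P$ and $P_1$. The product of the contributions is therefore at most $CK^6e^{-3\beta\mathcal E}$. This provides each of $P,P_1$ with a Gaussian weight in all its velocities, so that Lemma \ref{L4} applies. At a wall vertex, the bound in Lemma \ref{L4} a) holds trivially.

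The branch containing $e_2$ and $e'$ is kept fixed in Steps 2 and 3, and is integrated afterwards. The bounds below depend on it only through a factor $\la W\ra^2$. The sum of this factor over the choices of $e'$ is at most $C\la v_2\ra^2\exp(\frac\beta2\times\hbox{size of the branch})$. It is absorbed by the weights, since the statement involves $\beta/2$ instead of $\beta$.

\smallskip
\noindent
\textit{Step 2: integration in $w$.} Put $a:=x-X(s)$ and $D:=|a|$. The endpoint of $e$ at $P$ is within $\e$ of $x$. A contact between $e$ and $e'$ thus implies $|a+\tau(w-W)|\le2\e$ for some $\tau\in\R$. If $D\ge4\e$, then $|\tau||w-W|\ge D/2$, and
$$
\dist(w,W+\R a)\le\frac{2\e}{|\tau|}\le\frac{4\e\la W\ra}D\la w\ra\,.
$$
By Lemma \ref{L4}, integrating the velocities at $P$ other than $v_1$ gives at most
\begin{equation}\label{Step2}
C\la W\ra^2\min\big(1,(\e/D)^{6/5}\big)\,.
\end{equation}

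\smallskip
\noindent
\textit{Step 3: integration in $v_1$ and in the age $\tau:=s-s_1$.} Let $r\ge\e$. The condition $D\le r$ implies
\begin{equation}\label{Near}
|x_1-X(s_1)+\tau(v_1-W)|\le2r\,.
\end{equation}
We estimate its measure in three cases.

If $P$ is a collision vertex, $\tau$ is integrated against $\kappa\,d\tau$. For each $\tau$, (\ref{Near}) confines $v_1$ to a ball of radius $2r/|\tau|$. The measure is at most $C\int_\R\min(1,r^2/\tau^2)d\tau\le Cr$.

If $P$ and $P_1$ are wall vertices, then $v_1=(x-x_1)/\tau$ with $x\in\pl\Omega$, so that $dv_1=|\tau|^{-3}|v_1\cdot n(x)|\,d\tau dS(x)$. By (\ref{Short}),
$$
e^{-2c|v_1|^2}|v_1\cdot n(x_1)|\,dv_1\le C\min(|\tau|^{-1},|\tau|^{-3})\,e^{-c|x-x_1|^2/\tau^2}d\tau dS(x)\,.
$$
The integral of the last exponential over $\{x\in\pl\Omega\,|\,|x-X(s_1+\tau)|\le r\}$ is at most $C\min(r^2,\tau^2)\le Cr|\tau|$. Integrating in $\tau$ gives $Cr$ again.

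If $P$ is a wall vertex and $P_1$ a collision vertex, put $d:=\dist(x_1,\pl\Omega)$. When $d\ge2r$ one has $|\tau||v_1|\ge d-\e\ge d/2$. By (\ref{Near}), $v_1$ is then within $4r|v_1|/d$ of a fixed line. The measure is at most $C\min(1,(r/d)^{6/5})$, and the integral of this quantity over $x_1\in\Omega$ is at most $Cr$.

\smallskip
In all three cases, after integration in the last branch and in $(s_1,x_1,v_2)$, the set $\{D\le r\}$ has weighted measure at most $CK^6Tr$. Combining this with (\ref{Step2}) for $r=2^j\e$, we obtain the bound $CK^6T\sum_{j\ge0}2^{-6j/5}2^j\e\le CK^6T\e$.
\end{proof}

\subsection{Proof of the existence theorem}

We show that
\begin{equation}\label{SigmaBound}
\Pb(\sigma\le T)\le e^{-c(T)/\e}\quad\hbox{ with }c(T)>0\,,
\end{equation}
which implies Theorem \ref{T1} by (\ref{SigmaZeta}). Let $\theta(s):=\theta_0e^{-C_2(1+\kappa K)s}$, with $C_2$ to be chosen, and set
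$$
y(t):=\E e^{\theta(t\wedge\sigma)L_{t\wedge\sigma}}\,,\qquad z(s):=\E\big[\ind_{s\le\sigma}e^{\theta(s)L_{s-}}\big]\,.
$$
The function $z$ is bounded, and $z(s)\le\liminf_{t\uparrow s}y(t)$ by Fatou's lemma.

By Lemma \ref{L2} b) and c), collisions and visits of irregular spheres do not increase $y$. (One stops at the $j$-th visit, and lets $j\to+\infty$ by Fatou's lemma.) Free flight and the variation of $\theta$ contribute at most
\begin{equation}\label{Drift}
\big(C-C_2(1+\kappa K)\big)\,\E\int_0^{t\wedge\sigma}\theta L_se^{\theta L_s}ds\,.
\end{equation}
When a cluster with history $\T$ becomes irregular at time $s$, Lemma \ref{L2} d) shows that $e^{\theta L}$ increases by at most
$$
e^{\theta L_{s-}}(e^{C\theta|\T|}-1)\le C\theta e^{\theta L_{s-}}e^{\beta|\T|/2}\,,
$$
after reducing $\theta_0$ if necessary. The factor $e^{\theta L_{s-}}$ depends only on the rest of the gas, so that Proposition \ref{P1} applies.

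Consider first the clusters that hit an irregular sphere $j$. Take as the root the arc on which this happens, and use (\ref{Cyl}) and Lemma \ref{L3}. Their contribution is at most
$$
C\mu\e^2\,\E\int_0^{t\wedge\sigma}\theta e^{\theta L_s}\sum_j\int|v-v_j|Ke^{-4\beta|v|^2}dv\,ds
\le C\kappa K\,\E\int_0^{t\wedge\sigma}\theta L_se^{\theta L_s}ds\,.
$$
For $C_2$ large enough, this is cancelled by (\ref{Drift}).

Consider next the clusters in which two spheres recollide. The time of the recollision depends on the tree only. Their contribution is thus at most $\int_{[0,t]}z\,d\nu$, where $\nu$ is the distribution of that time under the tree measure weighted by $C\theta_0\mu e^{\beta|\T|/2}$. Prolonging such a tree to the horizon $T$ gives a tree that is not proper, from which the original one is recovered by stopping at the first extra contact. By Lemma \ref{L5},
$$
\nu([0,T])\le C\theta_0\mu K^6T\e=C\theta_0K^6\kappa T/\e\,.
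$$

Altogether $y(t)\le1+\int_{[0,t]}z\,d\nu$ and $z(s)\le1+\int_{[0,s)}z\,d\nu$. Gronwall's lemma gives $y(T)\le e^{\nu([0,T])}$. Since $\kappa KT\le1$, we have $\theta(T)\ge\theta_0e^{-C_2(1+T)}$. On the event $\{\sigma\le T\}$ we have $L_\sigma\ge\delta/\e$, and therefore
$$
\Pb(\sigma\le T)\le\exp\Big(\frac{\theta_0}\e\big(CK^6\kappa T-\delta e^{-C_2(1+T)}\big)\Big)\,.
$$
As $K=Ce^{CT}$, the exponent is negative under (\ref{Time}) with $C_0$ large enough. This proves (\ref{SigmaBound}) and Theorem \ref{T1}. \qed

\section{The limiting kinetic equation}

Before time $\sigma$, the irregular spheres carry a fraction $O(\e)$ of the mass and of the energy. It remains to find the evolution of the regular ones.

\subsection{A density in the perforated domain}

Let $\m_{t,x,v}$ be the measure on trees with horizon $t$ rooted at a final vertex $(x,v)$, that is, the product of the kernels of the past branch at $(t,x,v)$. For each realization of the gas, define
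\begin{equation}\label{Phi}
\varphi_\e(t,x,v):=\ind_{t<\sigma}\int\ind_{\T\ \mathrm{avoids}\ \xi}\,\m_{t,x,v}(d\T)\,,
\end{equation}
and $\varphi_\e=0$ for $x\notin\Omega$. The balls of radius $\e$ around the centers of the gas act in (\ref{Phi}) as moving, absorbing holes, inside which $\varphi_\e$ vanishes. By Lemma \ref{L3},
\begin{equation}\label{PhiBound}
0\le\varphi_\e\le Ke^{-4\beta|v|^2}\,.
\end{equation}

This density describes both the spheres and their collisions. To state this, let $\tilde\pi^\e_t$ be the part of $\ind_{t<\sigma}\pi^\e_t$ due to the regular spheres. For a bounded Borel function $H(s,x,v,v_*,\omega)$, let $\mu N_t(H)$ be the sum of $H$ over the collisions between two distinct regular clusters up to time $t\wedge\sigma$. Here $v,v_*$ are the incoming velocities, and each collision is counted for both orderings of the pair. Finally, set
$$
I_t(H):=\kappa\int_0^t\!\!\int H\,\varphi_\e(s,x,v)\varphi_\e(s,x+\e\omega,v_*)\,b\,d\omega dv_*dvdxds\,.
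$$

\begin{Lemma}\label{L6}
For each $t\le T$ and all bounded Borel functions $h$ and $H$,
$$
\E|\tilde\pi^\e_t(h)-\la\varphi_\e(t),h\ra|+\E|N_t(H)-I_t(H)|\le C\sqrt\e\,.
$$
\end{Lemma}

\begin{proof}
We first estimate the effect on $\varphi_\e$ of adding to $\xi$ a regular cluster whose history $\T$ avoids $\xi$ up to time $s$. This only creates new holes. Root a tree $\T'$ that touches them at an arc where it first does so. By (\ref{Cyl}) and the bound $\psi\eta\le K^2e^{-3\beta|v|^2}$, we find that, for each $s'\le s$,
\begin{equation}\label{Insert}
\begin{aligned}
\iint\la v\ra\big|\varphi_\e[\xi\cup\T]-\varphi_\e[\xi]\big|(s')\,dxdv
&\le2\int|\T'|\ind_{\T'\ \mathrm{touches}\ \T}\,\m_{s'}(d\T')
\\
&\le C(\e^2+\e^3)|\T|\,.
\end{aligned}
\end{equation}
The term $\e^3$ accounts for overlaps at time $0$.

Let $F(r):=\sqrt{1+r^2}-1$. Then $|F'|\le1$, $0\le F''\le1$ and $F(r)\le rF'(r)$. By Jensen's inequality, it suffices to prove that $\E F(Z)\le C\e$ for each of the two differences $Z$ in the statement.

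Take $Z=\tilde\pi^\e_t(h)-\la\varphi_\e(t),h\ra$, and let $h(\T)$ be the sum of $h$ over the final vertices of $\T$. By Proposition \ref{P1} and (\ref{Phi}), $\E[ZF'(Z)]$ equals
$$
\E\Big[\ind_{t<\sigma}\int h(\T)\ind_{\T\ \mathrm{avoids}\ \xi}
\Big(\ind_{\T\ \mathrm{proper}}F'(Z[\xi\cup\T])-F'(Z[\xi])\Big)\m_t(d\T)\Big].
$$
The trees that are not proper contribute $O(\e)$ by Lemma \ref{L5}. For the others, $|Z[\xi\cup\T]-Z[\xi]|\le C\e^2|\T|$, by (\ref{Insert}) and since $1/\mu=O(\e^2)$. They contribute $O(\e^2)$ by Lemma \ref{L3}.

Now take $Z_s=N_s(H)-I_s(H)$. The jumps of $Z$ are $O(1/\mu)$, and their expected number is $O(\mu)$ by Proposition \ref{P1} and Lemma \ref{L3}. Hence
$$
\E F(Z_t)=\E\int_0^tF'(Z_{s-})\,dN_s(H)-\E\int_0^tF'(Z_{s-})\,dI_s(H)+O(\e^2)\,.
$$
In the first term, apply Proposition \ref{P1} to the cluster formed at time $s$, rooted at its last collision. This term becomes the expectation of
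$$
\kappa\int_0^{t\wedge\sigma}\!\!\int Hb\iint\ind_{\T\ \mathrm{proper}}\ind_{\T\ \mathrm{avoids}\ \xi}\,F'(Z_{s-}[\xi\cup\T])\,d\m_{s,x,v}\,d\m_{s,x+\e\omega,v_*}\,d\omega dv_*dvdxds\,,
$$
where $\T$ is the union of the two branches. Now $\T$ avoids $\xi$ exactly when both branches do. The second term is therefore the same expression, without $\ind_{\T\ \mathrm{proper}}$ and with $Z_{s-}[\xi]$ in place of $Z_{s-}[\xi\cup\T]$.

The trees that are not proper contribute $O(\e)$, by Lemma \ref{L5} applied to their prolongations. The others do not disturb the gas before time $s$, so that $|Z_{s-}[\xi\cup\T]-Z_{s-}[\xi]|\le C\e^2|\T|$ by (\ref{PhiBound}) and (\ref{Insert}). Thus $\E F(Z_t)\le C\e$.
\end{proof}

\subsection{Compactness of velocity averages}

The function $\varphi_\e$ oscillates at the scale of the holes, and $I_t$ is quadratic in $\varphi_\e$. As in \cite{BCG}, we pass to the limit in this product by velocity averaging. We use the following theorem of Golse, Lions, Perthame and Sentis \cite{GLPS}.

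\begin{Prop}\label{P2}
Let $g_j(t,x,v)$ be supported in a fixed compact subset of $\R\times\R^3\times\R^3$. If $g_j$ and $(\pl_t+v\cdot\nabla_x)g_j$ are bounded in $L^2$, then the sequence $\int g_j\,dv$ is relatively compact in $L^2(\R\times\R^3)$.
\end{Prop}

The next lemma requires no information on the arrangement of the holes.

\begin{Lemma}\label{L7}
Let $\e_j\to0$, and let $\varphi_j$ be any realization of $\varphi_{\e_j}$. If $\varphi_j\rightharpoonup g$ in $L^\infty((0,T)\times\Omega\times\R^3)$ weak-$*$, then for each $t\le T$ and each bounded Borel function $H$,
$$
I_t(H)\to\kappa\int_0^t\!\!\int H\,g(s,x,v)g(s,x,v_*)\,b\,d\omega dv_*dvdxds\,.
$$
\end{Lemma}

\begin{proof}
Put $\Phi_\tau(t,x,v):=(t+\tau,x+\tau v,v)$. Suppose that the segment $[x,x+\tau v]$ lies in $\Omega$, and consider a tree counted in $\varphi_j\circ\Phi_\tau(t,x,v)$. Either it has a collision vertex in $(t,t+\tau]$, or it is a prolongation of a tree counted in $\varphi_j(t,x,v)$. Root the trees of the first kind at that vertex and use Lemma \ref{L3}. For $\chi\in C^1_c((0,T)\times\Omega\times\R^3)$ with $\chi\ge0$, and $\tau>0$ small, this gives
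$$
\int\chi\,(\varphi_j\circ\Phi_\tau-\varphi_j)_+\le C\tau\,.
$$
The negative part, which contains the absorption by the holes, is then controlled too:
$$
\int\chi|\varphi_j\circ\Phi_\tau-\varphi_j|
=2\int\chi\,(\varphi_j\circ\Phi_\tau-\varphi_j)_+-\int(\chi\circ\Phi_{-\tau}-\chi)\varphi_j\le C\tau\,.
$$
Let $\varphi_j^\tau:=\frac1\tau\int_0^\tau\varphi_j\circ\Phi_s\,ds$. Then $\|\chi(\varphi_j^\tau-\varphi_j)\|_{L^1}\le C\tau$. Moreover
$$
(\pl_t+v\cdot\nabla_x)\varphi_j^\tau=(\varphi_j\circ\Phi_\tau-\varphi_j)/\tau
$$
is bounded for fixed $\tau$. Applying Proposition \ref{P2} to $\chi\varphi_j^\tau$ and letting $\tau\to0$, we see that $\int\chi\varphi_j\,dv$ is relatively compact in $L^1$.

Extend $g$ by $0$ for $x\notin\Omega$. In view of (\ref{PhiBound}), we conclude that, for each $\chi_*\in C^1_c(\R^3)$ and uniformly in $\omega$,
$$
\int\chi_*(v_*)\varphi_j(s,x+\e_j\omega,v_*)\,dv_*\to\int\chi_*(v_*)g(s,x,v_*)\,dv_*
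$$
strongly in $L^1((0,T)\times\R^3)$. Hence the product $\varphi_j(s,x,v)\varphi_j(s,x+\e_j\omega,v_*)$ converges to $g(s,x,v)g(s,x,v_*)$ when tested against $\chi_0(s,x,v,\omega)\chi_*(v_*)$, with $\chi_0$ continuous and compactly supported. These functions span a dense subspace of $L^1$, so that the convergence holds in $L^\infty$ weak-$*$. Large velocities are controlled by (\ref{PhiBound}), and the lemma follows.
\end{proof}

\subsection{Uniqueness for the limiting equation}

\begin{Lemma}\label{L8}
Two functions bounded by $Ce^{-c|v|^2}$ and satisfying (\ref{Mild}) for a.e. $t\in[0,T]$ coincide almost everywhere.
\end{Lemma}

\begin{proof}
Let $g$ be their difference. Since $U_t$ does not increase the supremum norm, for each $r\ge1$ and a.e. $t$ we have
$$
\|g(t)\|_{L^1}\le C\int_0^t\|\la v\ra g(s)\|_{L^1}ds\le Cr\int_0^t\|g(s)\|_{L^1}ds+Ce^{-cr^2/2}\,.
$$
By Gronwall's lemma $\|g(t)\|_{L^1}\le Ce^{CrT-cr^2/2}$, and we let $r\to+\infty$.
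\end{proof}

\subsection{Proof of the convergence theorem}

Fix $t\le T$ and a bounded Borel function $h$, and set
$$
u(s):=U_{t-s}h\,,\qquad H_{t,h}:=u(s,x,v')-u(s,x,v)\,.
$$
We follow the sum of $u(s,x_i(s),v_i(s))/\mu$ over the regular spheres up to time $t\wedge\sigma$. It is constant between events, and changes in three ways.

The jumps at visits have conditional mean zero, by definition of $U$, and size $O(1/\mu)$. By Proposition \ref{P1} and Lemma \ref{L3}, the expected number of visits of regular spheres is $O(\mu)$. These jumps therefore add up to a martingale with variance $O(1/\mu)$. The jumps at collisions between distinct regular clusters add up to $N_t(H_{t,h})$. Finally, on the event $\{t<\sigma\}$, at most $\delta/\e$ spheres become irregular, which changes the sum by $O(\e)$. By (\ref{SigmaBound}),
$$
\tilde\pi^\e_t(h)-\tilde\pi^\e_0(U_th)-N_t(H_{t,h})\to0\quad\hbox{ in probability.}
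$$
Besides, $\varphi_\e(0)=f^{in}$ outside the holes, whose expected volume is $O(\mu\e^3)=O(\e)$. Lemma \ref{L6} then shows that
$$
r_\e(t,h):=\la\varphi_\e(t),h\ra-\la f^{in},U_th\ra-I_t(H_{t,h})
$$
tends to $0$ in probability. By (\ref{PhiBound}), $r_\e$ is bounded uniformly in $t$, $\e$ and $\xi$, so that $\E\int_0^T|r_\e(t,h)|\,dt\to0$ as well.

Fix $t_1\le T$, a bounded Borel function $h_1$, and a countable subset $\mathcal H$ of $C_c(\Omega\times\R^3)$ that is dense for the uniform norm. Given a sequence $\e\to0$, realize the corresponding systems on one probability space. Along a subsequence, almost surely,
$$
r_\e(t_1,h_1)\to0\,,\qquad\int_0^T|r_\e(t,h)|\,dt\to0\quad\hbox{ for all }h\in\mathcal H\,.
$$
Fix a realization with these properties, and let $g$ be a weak-$*$ limit point of $\varphi_\e$. By Lemma \ref{L7} and the weak form of the collision integral, along the corresponding subsequence,
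$$
I_t(H_{t,h})\to\kappa\int_0^t\la Q(g,g)(s),U_{t-s}h\ra\,ds
$$
for every $t$ and every bounded $h$. Thus $g$ satisfies (\ref{Mild}) for a.e. $t$ and all $h\in\mathcal H$. Both sides of (\ref{Mild}) are integrals of $h$ against finite measures, so that the identity extends to all bounded Borel functions. By Lemma \ref{L8}, $g$ is a function $f$ that depends neither on the realization nor on the subsequence.

Since $r_\e(t_1,h_1)\to0$, the quantity $\la\varphi_\e(t_1),h_1\ra$ converges to the right-hand side of (\ref{Mild}) at $(t_1,h_1)$. The initial sequence being arbitrary, this holds in probability as $\e\to0^+$. By (\ref{PhiBound}), that right-hand side is given for every $t_1$ by a density between $0$ and $Ke^{-4\beta|v|^2}$. After modification on a null set of times, $f$ is therefore a solution of $(B)$. Together with Lemma \ref{L8}, this proves statement (1).

By Lemma \ref{L6}, $\tilde\pi^\e_t(h)\to\la f(t),h\ra$ in probability for bounded $h$. By Proposition \ref{P1}, the measure $\E\tilde\pi^\e_t$ has a density at most $Ke^{-4\beta|v|^2}$, so that this convergence extends to $|h|\le C(1+|v|^2)$. Finally, on the event $\{\sigma>T\}$, Lemma \ref{L2} a) gives
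$$
|\pi^\e_t(h)-\tilde\pi^\e_t(h)|\le CL_t/\mu\le C\e\,.
$$
Statement (2) now follows from (\ref{SigmaZeta}) and (\ref{SigmaBound}). \qed

\section{Final remarks and open problems}

Theorems \ref{T1} and \ref{T2} extend Lanford's theorem to thermal walls, for any bounded $C^2$ vessel and any temperature profile bounded above and below. They do not extend the theorem of Deng, Hani and Ma: the time interval is limited by (\ref{Time}), even when the solution of $(B)$ is known to be global, as in \cite{EGKM}. There are two obstacles. The sum over trees in Lemma \ref{L3} cannot be expected to converge once a giant cluster appears. In addition, we let the irregular spheres behave in the worst way allowed by Lemma \ref{L2}, whereas most of them should lose their correlations at the wall.

Space dimension $3$ is critical for the proof of Theorem \ref{T1}. A fraction $O(\e)$ of the $O(\e^{-2})$ spheres is irregular, so that their diameters add up to a length of order one, which (\ref{Time}) makes small. In higher dimensions one would have to bound each irregular cluster separately. We also do not know whether $\zeta=+\infty$ almost surely when $\e$ is fixed and $N\e$ is large.

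Assumption (\ref{Hyp}) excludes walls with a specular component. Lemma \ref{L5} uses the fact that the emitted velocity has a density, and a curved mirror could refocus two spheres that have just collided.

Finally, the proof of molecular chaos in section 5 never computes the distribution of free path lengths among the holes. It uses only the possibility of removing a cluster without disturbing the rest of the gas, and the compactness of velocity averages. It would be interesting to find a substitute for the first property in systems where all the particles interact weakly, such as hard spheres with an additional mean field force.

\end{document}
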